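\documentclass[reqno]{amsart}

\usepackage{a4wide}
\usepackage{mathtools}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{esint}
\numberwithin{equation}{section}
\usepackage[colorlinks,citecolor=green,linkcolor=red]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lip}{{\rm lip}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\fr}{\penalty-20\null\hfill\(\blacksquare\)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
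\newtheorem{remark}[theorem]{Remark}

\title[Poincar\'e measures on closed subsets of the Euclidean space]{Uniqueness and uniform rectifiability of Poincar\'e measures on closed subsets of the Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\keywords{Poincar\'e inequality, weighted Euclidean space, uniform rectifiability, Muckenhoupt weight, Carleson estimate}
\subjclass[2020]{46E36, 28A75, 42B35, 30L99}
\begin{abstract}
A Radon measure on \(\R^d\) is a Poincar\'e measure if it turns its support into a doubling space with a \(p\)-Poincar\'e inequality for some finite \(p\). No regularity of the support is assumed, and its dimension may change with both location and scale. We prove that a Poincar\'e measure is determined by its support, up to a Muckenhoupt weight. We also prove that it is uniformly rectifiable, meaning that its distance from flat measures obeys a square Carleson estimate. These results classify the Poincar\'e measures on any closed set that carries one, and they identify their null sets. The proof rests on a square function estimate valid for every Radon measure.
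\end{abstract}
\maketitle

\section*{Introduction}
A large part of first-order calculus can be carried out on any metric measure space that is doubling and supports a Poincar\'e inequality \cite{HeK,Che}. Both assumptions involve the measure, and one may ask how much freedom they leave once the metric space has been fixed. In general they leave a great deal: A.\ Schioppa \cite{Sch} constructed a compact geodesic space on which they hold for a continuum of mutually singular measures. In the Euclidean space, by contrast, a good Sobolev calculus is known to constrain the measure. Using the decomposability bundle of \cite{AM} and the structure theorem of \cite{DPR}, S.\ Di Marino, D.\ Lu\v{c}i\'{c} and E.\ Pasqualetto \cite{DLP} showed that the gradient is closable in \(L^2(\mu)\) only if \(\mu\ll\mathcal L^d\); see also \cite{ABM}. Likewise, let us call \(\mu\) a \emph{Poincar\'e measure} if its support, equipped with \(\mu\) and with the Euclidean distance, is doubling and supports a \(p\)-Poincar\'e inequality for some \(p<\infty\). Such a measure is a sum of rectifiable measures of various dimensions, cf.\ \cite[Section 14]{Che} and \cite{DMR,CES}. These statements concern almost every point. They say nothing about a prescribed scale, nor about the sets that \(\mu\) is forced to charge.
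\medskip

Our main result is that, in the Euclidean space, the support determines the measure in a quantitative way (cf.\ Theorem \ref{thm:main}):
\begin{equation}\tag{\(\star\)}\label{eq:star}
\text{Any two Poincar\'e measures on }\R^d\text{ with the same support are }A_\infty\text{-equivalent.}
\end{equation}
More precisely, let \(\mu\) be a Poincar\'e measure with support \(X\). Then a doubling measure \(\nu\) with support \(X\) is a Poincar\'e measure if and only if it is \(A_\infty\)-equivalent to \(\mu\), and this happens if and only if \(\nu\) is \emph{uniformly rectifiable}, in the sense that
\[
\int_{B(x,R)}\int_0^R\alpha_\nu(y,r)^2\,\frac{\d r}{r}\,\d\nu(y)\leq C\,\nu\big(B(x,R)\big)
\quad\text{ for all }x\in X\text{ and }R>0.
\]
Here \(\alpha_\nu(y,r)\) is the normalised Kantorovich distance in \(B(y,r)\) between \(\nu\) and the flat measures of all dimensions. These coefficients were introduced by X.\ Tolsa \cite{Tol} for Ahlfors regular measures, and were studied for doubling measures in \cite{ADT,ATT}.

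The closest earlier result is due to J.\ Azzam \cite{Azz}: an Ahlfors \(n\)-regular subset of \(\R^d\), \(n\geq2\), whose surface measure supports an \(n\)-Poincar\'e inequality is uniformly rectifiable. More recently, A.\ Merlo \cite{Mer} obtained the uniform rectifiability of Ahlfors regular measures from a quantitative Rademacher property. The Poincar\'e measures whose support is the real line were identified in \cite{BBK}. In all these works the dimension is fixed in advance, while for a general Poincar\'e measure it is not. The strip \(\R\times[0,1]\) is two-dimensional at small scales and one-dimensional at large scales, the grid \((\Z\times\R)\cup(\R\times\Z)\) behaves in the opposite way, and a suitably weighted segment can be attached to a square. There are also examples with no manifold points \cite{MTW}. Thus there is no reference measure to compare \(\mu\) with, and the proof has to produce one at each scale.
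\medskip

We do not use \cite{AM,DPR}. The argument is organised as follows:
\begin{itemize}
\item[\(\rm a)\)] Given any Radon measure \(\mu\), we attach to each dyadic cube \(Q\) a symmetric matrix \(A_Q\geq0\), obtained by minimising an energy with affine boundary data. It is a finite-scale substitute for the tangent bundle of \(\mu\). The minimal energies form a bounded submartingale, and as a consequence \(\mu\) is invariant along the range of \(A_Q\) up to square-summable errors. See Theorem \ref{thm:universal}.
\item[\(\rm b)\)] The Poincar\'e inequality forces the support to be thin in the remaining directions. A contraction argument then yields uniform rectifiability; cf.\ Theorem \ref{thm:UR}. The same submartingale bounds the average number of times that the approximating plane can turn or change dimension; cf.\ Proposition \ref{prop:regimes}.
\item[\(\rm c)\)] As long as the plane stays put, every uniformly rectifiable measure is comparable to the Lebesgue measure of that plane, off a small set; see Proposition \ref{prop:flat}. Concatenating these ranges of scales gives \eqref{eq:star}.
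\end{itemize}
The subadditive energies in a), and the idea that their additivity defect controls the fluxes, come from homogenisation theory \cite{DMM,AS}. The passage from a Carleson estimate to the \(A_\infty\) condition is modelled on \cite{FKP,Buc}, and the stopping-time scheme in c) on the corona decompositions of \cite{DS}.

Finally, we read off the null sets of a Poincar\'e measure from the geometry of its support (Theorem \ref{thm:null}). If \(X_n\) is the set of points where \(X\) has an \(n\)-dimensional tangent plane, then
\[
\mu\text{ is a Poincar\'e measure with support }X\quad\Longrightarrow\quad
\mu\ll\sum_{n=0}^d\Haus^n|_{X_n}\ll\mu.
\]

\section{Preliminaries}
Balls are open and Euclidean, \(B_r\coloneqq B(0,r)\), and \(tB\) is the concentric dilate of a ball \(B\). Measures on \(\R^d\) are Radon, non-negative and non-zero. Given a linear subspace \(V\), we write \(\pi_V\) and \(\pi_V^\perp\) for the orthogonal projections onto \(V\) and \(V^\perp\). The letters \(C,c,\theta\) denote positive constants, and \(\omega\) denotes a non-decreasing function with \(\omega(t)\to0\) as \(t\to0\). They may change from line to line, but depend only on \(d\) and on the constants in the hypotheses. We write \(a\approx b\) if \(cb\leq a\leq Cb\).

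\subsection{Poincar\'e measures}
A measure \(\mu\) with support \(X\) is \emph{doubling} if \(\mu(2B)\leq C\mu(B)\) for every ball \(B\) centred in \(X\). In that case there is \(s_0>0\) such that
\begin{equation}\label{eq:lower_mass}
\mu\big(B(y,tr)\big)\geq c\,t^{s_0}\mu\big(B(x,r)\big)\quad\text{ for }x\in X,\ y\in X\cap B(x,r),\ t\in(0,1].
\end{equation}
In particular, a non-negative \(1\)-Lipschitz function with small mean on a ball is uniformly small on the part of \(X\) lying in a smaller concentric ball.

\begin{definition}[Poincar\'e measure]
A doubling measure \(\mu\) on \(\R^d\) with support \(X\) is a \emph{Poincar\'e measure} if there are \(p\in[1,\infty)\), \(\lambda\geq1\) and \(C>0\) such that
\begin{equation}\label{eq:PI}
\fint_B\Big|f-\fint_Bf\,\d\mu\Big|\,\d\mu\leq Cr\Big(\fint_{\lambda B}\lip(f)^p\,\d\mu\Big)^{1/p}
\end{equation}
for every ball \(B=B(x,r)\) with \(x\in X\) and every Lipschitz function \(f\colon X\to\R\). Here \(\lip(f)\) is the local Lipschitz constant of \(f\) on \(X\).
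\end{definition}
This is equivalent to the formulation with upper gradients \cite{Kei}. Since \eqref{eq:PI} persists when \(p\) increases, we may always assume \(p\geq2\). Note that \(\lip(f|_X)\leq|\nabla f|\) when \(f\) is smooth on \(\R^d\).

\begin{definition}[\(A_\infty\)-equivalence]
Two doubling measures \(\mu,\nu\) with the same support \(X\) are \emph{\(A_\infty\)-equivalent} if there are \(C,\theta>0\) such that
\[
\frac{\nu(E)}{\nu(B)}\leq C\Big(\frac{\mu(E)}{\mu(B)}\Big)^\theta\quad\text{ and }\quad
\frac{\mu(E)}{\mu(B)}\leq C\Big(\frac{\nu(E)}{\nu(B)}\Big)^\theta
\]
for every ball \(B\) centred in \(X\) and every Borel set \(E\subseteq B\).
\end{definition}
The next fact is known, see for instance \cite{EB}. We recall the short argument.
\begin{proposition}\label{prop:easy}
A doubling measure \(\nu\) that is \(A_\infty\)-equivalent to a Poincar\'e measure \(\mu\) is a Poincar\'e measure.
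\end{proposition}
\begin{proof}
Fix \(q>\max\{p,s_0\}\). By the Morrey inequality \cite[Theorem 5.1]{HaK}, the oscillation of a Lipschitz function \(f\) on \(X\cap B\) is at most \(Cr(\fint_{5\lambda B}\lip(f)^q\,\d\mu)^{1/q}\). Chebyshev's inequality and the layer-cake formula give \(\fint_{B'}g\,\d\mu\leq C(\fint_{B'}g^{2/\theta}\,\d\nu)^{\theta/2}\) for \(g\geq0\) and any ball \(B'\) centred in \(X\). Hence \(\nu\) satisfies \eqref{eq:PI} with exponent \(2q/\theta\).
\end{proof}

We shall need two kinds of cubes. For \(t\in\{0,\frac13,\frac23\}^d\), the \emph{dyadic grid} \(\D^t\) consists of the cubes \(2^{-k}\big([0,1)^d+m+(-1)^kt\big)\), with \(k\in\Z\) and \(m\in\Z^d\). Each grid is nested. We denote by \(\ell(Q)\) the side of \(Q\), and by \(Q^t_k(x)\) the cube of \(\D^t\) with side \(2^{-k}\) containing \(x\). For all \(x\) and \(k\), at least one of the cubes \(Q^t_k(x)\) contains \(B(x,2^{-k}/3)\). The second kind is adapted to a closed set.
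\begin{theorem}[Intrinsic cubes \cite{Chr,HyK}]\label{thm:cubes}
There are absolute constants \(\varrho,c\in(0,1)\) such that every closed set \(X\subseteq\R^d\) admits nested Borel partitions \(\mathcal Q_k\), \(k\in\Z\), with the following property. Each \(Q\in\mathcal Q_k\) has a centre \(x_Q\in X\) satisfying \(X\cap B(x_Q,c\,\ell(Q))\subseteq Q\subseteq B(x_Q,\ell(Q))\), where \(\ell(Q)\coloneqq\varrho^k\).
\end{theorem}
Intrinsic cubes of different generations are regarded as different. If \(\mu\) is doubling with support \(X\), then \(\mu(Q)\approx\mu(B(x,\ell(Q)))\) for all \(x\in Q\).

\subsection{Flatness coefficients}
Let \(X\subseteq\R^d\) be closed, \(x\in X\), and let \(V\) be a linear subspace of any dimension between \(0\) and \(d\). We set
\[
\beta(x,r,V)\coloneqq\frac1r\max\Big\{\sup_{y\in X\cap B(x,r)}\dist(y,x+V),\ \sup_{y\in(x+V)\cap B(x,r)}\dist(y,X)\Big\}.
\]
The triangle inequality gives, for subspaces \(V,W\) and for \(y\in X\) with \(B(y,s)\subseteq B(x,r)\),
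\begin{align}
\beta(y,s,V)&\leq2(r/s)\,\beta(x,r,V),\label{eq:F1}\\
\beta(x,r,W)&\leq\beta(x,r,V)+\|\pi_V-\pi_W\|,\label{eq:F2}\\
\|\pi_V-\pi_W\|&\leq2\beta(x,r,V)+2\beta(x,r,W).\label{eq:F3}
\end{align}
For \eqref{eq:F3}, approximate \(x+rv/2\) by a point of \(X\), where \(v\) is a unit vector of \(V\) or of \(W\). Recall that \(\|\pi_V-\pi_W\|<1\) implies \(\dim V=\dim W\).

A \emph{flat measure} is one of the form \(\sigma=a\,\Haus^n|_L\), where \(a\geq0\), \(n\in\{0,\dots,d\}\) and \(L\) is an affine \(n\)-plane. For a doubling measure \(\mu\) with support \(X\) and \(x\in X\), we define
\[
\alpha_\mu(x,r)\coloneqq\frac{1}{r\,\mu(B(x,r))}\inf_{\sigma\text{ flat}}\ \sup\bigg\{\Big|\int f\,\d(\mu-\sigma)\Big|\ \bigg|\ \Lip(f)\leq1,\ f=0\text{ outside }B(x,r)\bigg\}.
\]
Then \(\alpha_\mu\leq1\), and \(\alpha_\mu(x,r)\leq C\alpha_\mu(x,r')\) whenever \(r\leq r'\leq2r\). In particular, integrals of \(\alpha_\mu^2\) against \(\d r/r\) can be replaced by sums over dyadic scales, and vice versa.

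\begin{definition}[Uniform rectifiability]\label{def:UR}
A doubling measure \(\mu\) with support \(X\) is \emph{uniformly rectifiable} if there is \(C>0\) such that
\[
\int_{B(x,R)}\int_0^R\alpha_\mu(y,r)^2\,\frac{\d r}{r}\,\d\mu(y)\leq C\mu\big(B(x,R)\big)\quad\text{ for all }x\in X,\ R>0.
\]
\end{definition}
For Ahlfors regular measures this agrees with the notion of David and Semmes, by \cite{Tol}.

\begin{lemma}\label{lem:alpha}
Let \(\mu\) be doubling. There is \(\alpha_0>0\) with the following property. If \(\alpha\coloneqq\alpha_\mu(x,r)\leq\alpha_0\), then the infimum defining \(\alpha\) is attained at some \(\sigma=a\,\Haus^n|_L\), and the subspace \(V\) parallel to \(L\) satisfies
\[
\fint_{B(x,r/2)}\dist(y,L)\,\d\mu(y)\leq C\alpha r,\qquad\frac{\dist(x,L)}{r}+\beta(x,r/2,V)\leq\omega(\alpha).
\]
\end{lemma}
\begin{proof}
Normalise \(x=0\), \(r=1\), \(\mu(B_1)=1\), and let \(\sigma=a\,\Haus^n|_L\) be a competitor for which the supremum is a small number \(\eta\). Fix a Lipschitz function \(\chi\) with \(\mathbf 1_{B_{3/4}}\leq\chi\leq\mathbf 1_{B_1}\). Testing with \(\chi\min\{\dist(\cdot,L),2\}\) and using \eqref{eq:lower_mass}, we see that \(X\cap B_{2/3}\) lies within distance \(\omega(\eta)\) of \(L\). Hence \(\dist(\cdot,L)\leq2\) on \(B_1\), and the same test gives the first estimate with \(\eta\) in place of \(\alpha\). Testing with \(\chi\) gives \(a\approx1\). If \(y\in L\cap B_{2/3}\), \(t\leq1/3\) and \(X\cap B(y,t)=\emptyset\), then testing with \((t-|\cdot-y|)^+\) gives \(t^{n+1}\leq C\eta\). This proves the second estimate with \(\eta\) in place of \(\alpha\). Competitors with small \(\eta\) thus range in a compact family, so the infimum is attained.
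\end{proof}

\subsection{Muckenhoupt condition for martingales}
The following is a martingale form of classical facts from \cite{CF,FKP,Buc}.
\begin{lemma}\label{lem:martingale}
Let \((\F_k)_{k\geq0}\) be a filtration of finite \(\sigma\)-algebras, with \(\F_0\) trivial. Let \(\PP,\QQ\) be probability measures on \(\F\coloneqq\sigma(\bigcup_k\F_k)\) that charge every atom of every \(\F_k\). Let \(M_k\) be the density of \(\QQ\) with respect to \(\PP\) on \(\F_k\), and assume \(K^{-1}\leq M_{k+1}/M_k\leq K\). Suppose that, for some \(\Lambda\geq1\) and \(\eta\in(0,1)\), one of the following holds:
\begin{itemize}
\item[\(\rm i)\)] \(\QQ\big(\sup_{i\geq k}M_i>\Lambda M_k\,\big|\,\F_k\big)\leq1-\eta\) for all \(k\);
\item[\(\rm ii)\)] \(\EE_\QQ\big[\sum_{i\geq k}(M_{i+1}/M_i-1)^2\,\big|\,\F_k\big]\leq\Lambda\) for all \(k\).
\end{itemize}
Then \(\QQ(E)\leq C\,\PP(E)^\theta\) and \(\PP(E)\leq C\,\QQ(E)^\theta\) for all \(E\in\F\), with \(C,\theta\) depending only on \(K,\Lambda,\eta\).
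\end{lemma}
\begin{proof}
Assume i). When \(M_i\) first exceeds \(\Lambda M_k\), it is at most \(K\Lambda M_k\). Restarting at that time and iterating, we get \(\QQ(\sup_iM_i>(K\Lambda)^m)\leq(1-\eta)^m\). Hence \(\QQ(E)\leq(K\Lambda)^m\PP(E)+(1-\eta)^m\) for \(E\in\bigcup_k\F_k\), and so for all \(E\in\F\). Optimising in \(m\) gives the first inequality. The same proof works conditionally on an atom \(I\) of \(\F_k\). Since \(1/M_i\) is a \(\QQ\)-martingale, the event \(E\coloneqq\{\sup_{i\geq k}1/M_i\leq2/M_k\}\) has \(\QQ(E|I)\geq1/2\), whence \(\PP(E|I)\geq(2C)^{-1/\theta}\). This is condition i) with the roles of \(\PP\) and \(\QQ\) exchanged, and the second inequality follows.

Assume ii), and put \(q_i\coloneqq M_{i+1}/M_i\). Then
\[
\EE_\QQ[\log q_i|\F_i]\leq\EE_\QQ[q_i-1|\F_i]=\EE_\PP[(q_i-1)^2|\F_i]\leq K\,\EE_\QQ[(q_i-1)^2|\F_i].
\]
Thus \(\EE_\QQ[\log(M_T/M_k)|\F_k]\leq K\Lambda\) for every bounded stopping time \(T\geq k\). The negative part of this logarithm is at most \(M_k/M_T\), which has conditional expectation \(1\). By Chebyshev's inequality, i) holds with \(\eta=1/2\) and with \(\exp(2K\Lambda+2)\) in place of \(\Lambda\).
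\end{proof}

\section{A square function estimate on the weighted Euclidean space}
In this section \(\mu\) is an arbitrary Radon measure on \(\R^d\). We fix an exponent \(p\geq2\) and one of the grids \(\D^t\), and we only consider cubes of positive measure. All constants depend on \(d\) and \(p\) alone.
\medskip

For a cube \(Q\), let \(\mathcal G_Q\) be the closure in \(L^p(\mu|_Q;\R\times\R^d)\) of the pairs \((\phi,\nabla\phi)\) with \(\phi\in C^\infty_c({\rm int}\,Q)\). Given \(z\in\R^d\), we define
\[
W_Q(z)\coloneqq\min_{(u,v)\in\mathcal G_Q}\fint_Q\Big(|z+v|^p+\frac{|u|^p}{\ell(Q)^p}\Big)\,\d\mu.
\]
By uniform convexity the minimiser \((u,v)\) is unique and depends continuously on \(z\). Its \emph{flux} \(\xi^z_Q\coloneqq|z+v|^{p-2}(z+v)\) satisfies the Euler--Lagrange equation
\begin{equation}\label{eq:EL}
\int_Q\Big(\xi_Q^z\cdot v'+\frac{|u|^{p-2}u\,u'}{\ell(Q)^p}\Big)\,\d\mu=0\quad\text{ for every }(u',v')\in\mathcal G_Q.
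\end{equation}
The function \(W_Q\) is convex and \(p\)-homogeneous, with \(0\leq W_Q(z)\leq|z|^p\). Freezing the minimiser gives a \(C^1\) function that touches \(W_Q\) from above at \(z\). Therefore \(W_Q\) is differentiable, and
\begin{equation}\label{eq:gradW}
\nabla W_Q(z)=p\fint_Q\xi^z_Q\,\d\mu.
\end{equation}
Below, \(Q'\) always runs over the children of \(Q\). We first show that the \emph{additivity defect}
\[
D_Q(z)\coloneqq\sum_{Q'}\mu(Q')W_{Q'}(z)-\mu(Q)W_Q(z)
\]
controls both the variation and the divergence of the flux.
\begin{lemma}\label{lem:defect}
We have \(D_Q\geq0\). Moreover, if \(|z|\leq1\) and \(\psi\in C^1_c({\rm int}\,Q)\) satisfies \(|\psi|\leq\ell(Q)\), then
\[
\sum_{Q'}\int_{Q'}|\xi^z_{Q'}-\xi^z_Q|\,\d\mu+\Big|\int_Q\xi^z_Q\cdot\nabla\psi\,\d\mu\Big|\leq C\sqrt{D_Q(z)\,\mu(Q)}.
\]
\end{lemma}
\begin{proof}
By scaling, assume \(\ell(Q)=1\). Let \((u,v)\) be the minimiser on \(Q\), and let \((\tilde u,\tilde v)\) coincide on each child with the minimiser of that child. Then \((\tilde u,\tilde v)\in\mathcal G_Q\), and
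\[
\sum_{Q'}\mu(Q')W_{Q'}(z)=\int_Q\big(|z+\tilde v|^p+2^p|\tilde u|^p\big)\,\d\mu.
\]
We apply the elementary inequality \(|a|^p\geq|b|^p+p|b|^{p-2}b\cdot(a-b)+c\,(|a|+|b|)^{p-2}|a-b|^2\) to the pairs \((z+\tilde v,z+v)\) and \((\tilde u,u)\). The linear terms cancel by \eqref{eq:EL}. Writing \(m\coloneqq|z+\tilde v|+|z+v|\), we obtain
\[
D_Q(z)\geq c\int_Q\big(m^{p-2}|\tilde v-v|^2+|\tilde u-u|^p+|\tilde u|^p\big)\,\d\mu.
\]
In particular \(D_Q(z)\geq0\) and \(\int_Q|u|^p\,\d\mu\leq CD_Q(z)\). For \(|z|\leq1\) we have \(\int_Q(m^p+|u|^p)\,\d\mu\leq C\mu(Q)\), hence \(\int_Q(m^{p-2}+|u|^{p-2})\,\d\mu\leq C\mu(Q)\). Now \(|\xi^z_{Q'}-\xi^z_Q|\leq Cm^{p-2}|\tilde v-v|\) on \(Q'\), while \eqref{eq:EL} gives \(|\int_Q\xi^z_Q\cdot\nabla\psi\,\d\mu|\leq\int_Q|u|^{p-1}\,\d\mu\). The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

Fix a non-negative \(\rho\in C_c^\infty(B_1)\) with \(\rho(0)>0\). We associate to \(Q\) the symmetric matrix
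\[
A_Q\coloneqq\int W_Q(z)\,\nabla^2\rho(z)\,\d z.
\]
It satisfies \(|A_Q|\leq C\), and it is positive semidefinite because \(W_Q\) is convex. We write \([\,\cdot\,]_{1/2}\) for the H\"older seminorm of exponent \(1/2\).

\begin{theorem}[Square function estimate]\label{thm:universal}
Let \(\mu\) be any Radon measure on \(\R^d\). There are numbers \(\delta_Q\geq0\) such that the following properties hold for every cube \(Q\):
\begin{itemize}
\item[\(\rm i)\)] \(W_Q(e)\leq\omega(A_Qe\cdot e)\) for every unit vector \(e\).
\item[\(\rm ii)\)] \(\big|A_Q\int\nabla\psi\,\d\mu\big|\leq\delta_Q\,\mu(Q)\,\ell(Q)^{1/2}[\nabla\psi]_{1/2}\) for every \(\psi\in C^{1,1/2}_c({\rm int}\,Q)\).
\item[\(\rm iii)\)] \(\sum_{P\subseteq Q}\delta_P^2\,\mu(P)\leq C\mu(Q)\).
\item[\(\rm iv)\)] For every \(\eta>0\) there is a Borel function \(J\) with \(\int_QJ\,\d\mu\leq C\eta^{-2}\mu(Q)\) and the following property. For \(\mu\)-a.e.\ \(x\in Q\), the decreasing sequence of cubes \(P\subseteq Q\) containing \(x\) splits into \(J(x)+1\) blocks of consecutive cubes, and within each block the matrices \(A_P\) differ by at most \(2\eta\).
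\end{itemize}
\end{theorem}
\begin{proof}
\textsc{Step 1.} The convex \(p\)-homogeneous functions \(W\) with \(0\leq W\leq|\cdot|^p\) form a compact family for locally uniform convergence. If such a function satisfies \(\int W\partial_e^2\rho\,\d z=0\), then the non-negative measure \(\partial_e^2W\) vanishes near the origin. Thus \(t\mapsto W(te)=t^pW(e)\) is affine for small \(t>0\), which forces \(W(e)=0\). Item i) follows by compactness.

\textsc{Step 2.} Define \({\sf B}(Q)\coloneqq\mu(Q)\int_{B_1}(W_Q+W_Q^2)\,\d z\), so that \(0\leq{\sf B}(Q)\leq C\mu(Q)\). Let \(\mathcal P\) be a finite partition of \(Q\) into dyadic cubes. Lemma \ref{lem:defect} gives \(\sum_{P\in\mathcal P}\mu(P)W_P\geq\mu(Q)W_Q\). Expanding the square, we deduce that
\[
\sum_{P\in\mathcal P}\mu(P)(W_P-W_Q)^2\leq\sum_{P\in\mathcal P}\mu(P)W_P^2-\mu(Q)W_Q^2.
\]
Consequently,
\begin{equation}\label{eq:bellman}
\sum_{P\in\mathcal P}\mu(P)|A_P-A_Q|^2\leq C\Big(\sum_{P\in\mathcal P}{\sf B}(P)-{\sf B}(Q)\Big).
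\end{equation}
To prove iv), start from \(Q\) and begin a new block whenever \(A_P\) differs by more than \(\eta\) from the first matrix of the current block. Let \(J(x)\) count these events. Truncate the construction at a finite generation, and apply \eqref{eq:bellman} to the successive stopping partitions. The right-hand sides telescope to at most \(C\mu(Q)\), and iv) follows by monotone convergence.

Next, define \(\gamma_Q\geq0\) by \(\gamma_Q^2\mu(Q)\coloneqq\sum_{Q'}{\sf B}(Q')-{\sf B}(Q)\). Then
\begin{equation}\label{eq:gamma}
\int_{B_1}D_Q(z)\,\d z\leq\gamma_Q^2\mu(Q),\qquad\sum_{P\subseteq Q}\gamma_P^2\mu(P)\leq C\mu(Q).
\end{equation}

\textsc{Step 3.} Consider on \(Q\) the matrix fields
\[
F_Q\coloneqq-p\int\nabla\rho(z)\otimes\xi^z_Q\,\d z,\qquad G_Q\coloneqq F_Q-A_Q,
\]
where the integral is taken in \(L^1(\mu|_Q)\). By \eqref{eq:gradW} and an integration by parts, \(\int_QG_Q\,\d\mu=0\). Also \(\int_Q|G_Q|\,\d\mu\leq C\mu(Q)\). Integrating Lemma \ref{lem:defect} in \(z\), and using \eqref{eq:bellman} and \eqref{eq:gamma}, we get
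\begin{equation}\label{eq:FG}
\sum_{Q'}\int_{Q'}|G_{Q'}-G_Q|\,\d\mu\leq C\gamma_Q\mu(Q),\qquad
\Big|\int_QF_Q\nabla\psi\,\d\mu\Big|\leq C\gamma_Q\mu(Q)\frac{\sup|\psi|}{\ell(Q)}.
\end{equation}
Let \(\psi\) be as in ii), with \([\nabla\psi]_{1/2}=1\). Then \(\sup|\psi|\leq C\ell(Q)^{3/2}\). For \(P\subseteq Q\), put \(I(P)\coloneqq\int_PG_P\nabla\psi\,\d\mu\) and pick \(x_P\in P\). Since the fields \(G_P\) have zero mean, we have \(|I(P)|\leq C\ell(P)^{1/2}\mu(P)\) and
\[
\Big|I(P)-\sum_{P'}I(P')\Big|=\Big|\sum_{P'}\int_{P'}(G_P-G_{P'})\big(\nabla\psi-\nabla\psi(x_P)\big)\,\d\mu\Big|\leq C\ell(P)^{1/2}\gamma_P\mu(P).
\]
Summing over all generations gives \(|I(Q)|\leq C\sum_{P\subseteq Q}\ell(P)^{1/2}\gamma_P\mu(P)\). Since \(A_Q=F_Q-G_Q\), this and \eqref{eq:FG} prove ii) with
\[
\delta_Q\coloneqq\frac{C}{\mu(Q)}\sum_{P\subseteq Q}\Big(\frac{\ell(P)}{\ell(Q)}\Big)^{1/2}\gamma_P\,\mu(P).
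\]
By Cauchy--Schwarz, \(\delta_Q^2\mu(Q)\leq C\sum_{P\subseteq Q}(\ell(P)/\ell(Q))^{1/2}\gamma_P^2\mu(P)\). Exchanging the order of summation and using \eqref{eq:gamma}, we obtain iii).
\end{proof}

\section{Uniform rectifiability of Poincar\'e measures}
We now fix a Poincar\'e measure \(\mu\) with support \(X\) and constants \(p\geq2\), \(\lambda\), and we write \(\alpha=\alpha_\mu\). We apply Theorem \ref{thm:universal} to all the grids \(\D^t\), and we set
\[
r_k\coloneqq\frac{2^{-k}}{30\lambda},\qquad\delta_k(x)\coloneqq\sum_t\delta_{Q^t_k(x)},
\]
where cubes of measure zero contribute nothing. Item iii) of that theorem and the doubling property give
\begin{equation}\label{eq:delta_Carleson}
\fint_{B(x_0,r_{k_0})}\sum_{k\geq k_0}\delta_k(x)^2\,\d\mu(x)\leq C\quad\text{ for all }x_0\in X,\ k_0\in\Z.
\end{equation}
For \(x\in X\) and \(k\in\Z\), let \(Q_k(x)\) be one of the cubes \(Q_k^t(x)\) that contain \(B(x,10\lambda r_k)\). Note that \(\mu(Q_k(x))\approx\mu(B(x,r_k))\). By the \emph{normalisation at \((x,k)\)} we mean translating, dilating and multiplying \(\mu\) by a constant so that \(x=0\), \(r_k=1\) and \(\mu(B_1)=1\).
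\medskip

The first lemma describes \(\mu\) at a single scale where \(\delta_k(x)\) is small. It is the only place in this section where \eqref{eq:PI} is used.
\begin{lemma}\label{lem:one_scale}
There are \(\delta_0>0\) and a continuous function \(\Phi\colon[0,\infty)\to[0,1]\) with the following property. Suppose that \(\delta\coloneqq\delta_k(x)\leq\delta_0\). Then \(\Phi(A_{Q_k(x)})\) is the orthogonal projection \(\pi\) onto a subspace \(V=V_k(x)\), and
\begin{equation}\label{eq:one_scale_flat}
\beta(x,3r_k,V)\leq\omega(\delta).
\end{equation}
Moreover, let \(n\coloneqq\dim V\) and normalise at \((x,k)\). Then there are \(a\approx1\) and \(y_0\in V^\perp\) such that the map \(h(y)\coloneqq\pi_V^\perp y-y_0\) satisfies \(|h|\leq\omega(\delta)\) on \(X\cap B_9\), and
\begin{equation}\label{eq:moments}
\Big|\int_{B_9}f\circ\pi\,\d\mu-a\int_Vf\,\d\Haus^n\Big|+\Big|\int_{B_9}(f\circ\pi)\,h\,\d\mu\Big|\leq C\delta\,\Lip(f)
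\end{equation}
for every Lipschitz function \(f\colon V\to\R\) vanishing outside \(B_5\).
\end{lemma}
\begin{proof}
Normalise, and write \(Q=Q_k(x)\), \(A=A_Q\). Let \(\bar y\) be the barycentre of \(\mu|_{B_{10}}\), and let \(e\) be a unit vector. For \(\phi\in C_c^\infty({\rm int}\,Q)\), apply \eqref{eq:PI} on \(B_{10}\) to the function \(e\cdot y+\phi(y)\). This gives
\[
\int_{B_{10}}|e\cdot(y-\bar y)|\,\d\mu\leq C\Big(\fint_Q\big(|e+\nabla\phi|^p+|\phi|^p\big)\,\d\mu\Big)^{1/p}.
\]
Taking the infimum over \(\phi\) and using Theorem \ref{thm:universal} i), we find
\begin{equation}\label{eq:thin}
\int_{B_{10}}|e\cdot(y-\bar y)|\,\d\mu\leq\omega(Ae\cdot e).
\end{equation}
Suppose that \(Ae=\tau e\). Fix a non-negative \(\chi\in C_c^\infty(B_{10})\) equal to \(1\) on \(B_1\), and let \(\psi(y)\coloneqq\chi(y)\,e\cdot(y-\bar y)\). By \eqref{eq:thin}, there is \(c_0>0\) such that \(\int\partial_e\psi\,\d\mu\geq1-C\omega(\tau)\geq1/2\) whenever \(\tau\leq c_0\). In that case Theorem \ref{thm:universal} ii) gives \(\tau\leq C\delta\). Hence the spectrum of \(A\) lies in \([0,C\delta]\cup(c_0,\infty)\). Choose \(\delta_0\) so small that \(C\delta_0\leq c_0/2\), and choose \(\Phi\) equal to \(0\) on \([0,c_0/2]\) and to \(1\) on \([c_0,\infty)\). Then \(\Phi(A)\) projects onto the span \(V\) of the eigenvectors with eigenvalue larger than \(c_0\).

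Applying \eqref{eq:thin} to the other eigenvectors, and recalling \eqref{eq:lower_mass} and \(0\in X\), we get
\begin{equation}\label{eq:height}
|\pi_V^\perp y|\leq\omega(\delta)\quad\text{ for all }y\in X\cap B_9.
\end{equation}
We may assume \(\omega(\delta_0)\leq1\). Since \(A\geq c_0\) on \(V\), Theorem \ref{thm:universal} ii) also gives
\begin{equation}\label{eq:invariance}
\Big|\int\partial_v\psi\,\d\mu\Big|\leq C\delta\,|v|\,[\nabla\psi]_{1/2}\quad\text{ for all }v\in V,\ \psi\in C^{1,1/2}_c(B_{10}).
\end{equation}

Let \(f\) be as in the statement, with \(\int_Vf\,\d\Haus^n=0\). If \(n\geq1\), Bogovski\u{\i}'s theorem \cite[Theorem III.3.3]{Gal} provides \(\Psi\in W^{2,2n}_0(V\cap B_5;V)\) with \({\rm div}\,\Psi=f\) and \(\|\Psi\|_{W^{2,2n}}\leq C\|f\|_{W^{1,2n}}\); for \(n=1\) one takes a primitive. Extended by zero, \(\Psi\) has \(C^{1,1/2}\)-norm at most \(C\,\Lip(f)\). Let \(\zeta\in C_c^\infty(V^\perp\cap B_2)\) equal \(1\) on the closed unit ball, and let \(g\) be an affine function on \(V^\perp\) with bounded coefficients. Fix an orthonormal basis \((v_i)\) of \(V\), apply \eqref{eq:invariance} to \(v_i\) and \(\psi=(v_i\cdot\Psi\circ\pi)\,(\zeta g)\circ\pi_V^\perp\), and sum over \(i\). In view of \eqref{eq:height}, we obtain
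\begin{equation}\label{eq:mean_zero}
\Big|\int_{B_9}f(\pi y)\,g(\pi_V^\perp y)\,\d\mu(y)\Big|\leq C\delta\,\Lip(f).
\end{equation}
This is trivial if \(n=0\), since then \(f=0\).

Fix a Lipschitz function \(\varphi\geq0\) on \(V\) that vanishes outside \(B_2\), is bounded below on \(B_1\) and has integral \(1\). Define
\[
a\coloneqq\int_{B_9}\varphi\circ\pi\,\d\mu,\qquad y_0\coloneqq\frac1a\int_{B_9}\varphi(\pi y)\,\pi_V^\perp y\,\d\mu(y).
\]
Then \(a\approx1\), \(|y_0|\leq\omega(\delta)\) and \(\int_{B_9}(\varphi\circ\pi)h\,\d\mu=0\). For a general \(f\), estimate \eqref{eq:moments} follows by applying \eqref{eq:mean_zero} to \(f-\varphi\int_Vf\,\d\Haus^n\).

Finally, let \(z\in V\cap B_3\) and \(t\leq1\) be such that \(B(z,t)\) does not meet \(\pi(X\cap B_9)\). Then \eqref{eq:moments} with \(f=(t-|\cdot-z|)^+\) gives \(t^{n+1}\leq C\delta\). Together with \eqref{eq:height}, this proves \eqref{eq:one_scale_flat}.
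\end{proof}

The bound \(\omega(\delta)\) on the height \(h\) is too weak to be summed over scales. We improve it by comparison with a much smaller scale:
\begin{lemma}\label{lem:contraction}
For every integer \(l\geq10\) there is \(C_l>0\) such that, for all \(x\in X\) and \(k\in\Z\),
\[
\alpha(x,r_k)\leq C_l\,\delta_k(x)+C\,2^{-l}\fint_{B(x,2r_k)}\alpha(x',r_{k+l})\,\d\mu(x'),
\]
where \(C\) does not depend on \(l\).
\end{lemma}
\begin{proof}
Put \(s\coloneqq2^{-l}/10\). Since \(\alpha\leq1\), we may assume that \(\delta\coloneqq\delta_k(x)\) is as small as we wish in terms of \(s\). We normalise at \((x,k)\) and use the notation of Lemma \ref{lem:one_scale}.

Let \(F\) be \(1\)-Lipschitz and vanish outside \(B_1\), and set \(f(z)\coloneqq F(z+y_0)\) for \(z\in V\). Then \(|F-f\circ\pi|\leq|h|\), and both \(F\) and \(f\circ\pi\) vanish on \(X\cap B_9\setminus B_{3/2}\). Comparing \(\mu\) with \(a\,\Haus^n|_{y_0+V}\) by means of \eqref{eq:moments}, and then using Fubini's theorem and doubling, we get
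\[
\alpha(0,1)\leq C\delta+\int_{B_{3/2}}|h|\,\d\mu\leq C\delta+C\int_{B_2}\Big(\fint_{B(x',s)}|h|\,\d\mu\Big)\d\mu(x').
\]
It therefore suffices to prove that, for \(x'\in X\cap B_2\) and \(\alpha'\coloneqq\alpha(x',10s)\),
\begin{equation}\label{eq:contraction_claim}
\fint_{B(x',s)}|h|\,\d\mu\leq C_l\,\delta+Cs\,\alpha'.
\end{equation}
Fix \(\alpha_1\in(0,\alpha_0]\) such that the function \(\omega\) of Lemma \ref{lem:alpha} satisfies \(\omega(\alpha_1)\leq1/100\). We may assume that \(|h|\leq\alpha_1s/2\) on \(X\cap B_9\), so \eqref{eq:contraction_claim} is clear if \(\alpha'>\alpha_1\).

Suppose that \(\alpha'\leq\alpha_1\), and let \(L'\) and \(V'\) be given by Lemma \ref{lem:alpha} for the ball \(B(x',10s)\). By \eqref{eq:one_scale_flat} and \eqref{eq:F1} we may assume \(\beta(x',5s,V)\leq1/100\), so that \(\|\pi_V-\pi_{V'}\|\leq1/25\) by \eqref{eq:F3}. Hence \(L'\) is a graph over \(V\): there is an affine \(1\)-Lipschitz map \(g\colon V\to V^\perp\) with \(h=g\circ\pi\) on \(L'\). It follows that \(|h-g\circ\pi|\leq2\,\dist(\cdot,L')\). Writing \(m\coloneqq\mu(B(x',s))\), we deduce from Lemma \ref{lem:alpha} that
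\begin{equation}\label{eq:h_minus_g}
\int_{B(x',5s)}|h-g\circ\pi|\,\d\mu\leq Cs\,\alpha'm.
\end{equation}
Let \(G\) be the supremum of \(|g|\) on \(V\cap B(\pi x',2s)\). By \eqref{eq:h_minus_g}, it remains to show that \(G\leq C_l\delta+Cs\alpha'\), and we may assume \(G>0\).

Let \(\chi\colon V\to[0,1]\) be \(1/s\)-Lipschitz, equal to \(1\) on \(B(\pi x',s)\) and to \(0\) outside \(B(\pi x',2s)\). On \(X\cap B_9\), the function \(\chi\circ\pi\) vanishes outside \(B(x',5s)\). Since \(g\) is affine, the maps \(\chi\), \(\chi g/G\) and \(\chi|g|^2/G^2\) are \(C/s\)-Lipschitz, and \(\int_V\chi|g|^2\,\d\Haus^n\geq c\,s^nG^2\). For \(\delta\) small in terms of \(s\), the first part of \eqref{eq:moments} thus gives
\[
m\leq Cs^n,\qquad\int_{B_9}(\chi|g|^2)\circ\pi\,\d\mu\geq c\,s^nG^2.
\]
The second part of \eqref{eq:moments}, applied to the components of \(\chi g/G\), and \eqref{eq:h_minus_g} now yield
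\[
c\,s^nG\leq\frac1G\Big|\int_{B_9}\big((\chi g)\circ\pi\big)\cdot h\,\d\mu\Big|+\int_{B(x',5s)}|h-g\circ\pi|\,\d\mu\leq\frac{C\delta}{s}+Cs^{n+1}\alpha'.
\]
This is the required bound on \(G\).
\end{proof}

The gain of the factor \(2^{-l}\) allows us to sum over all scales:
\begin{theorem}[Uniform rectifiability]\label{thm:UR}
Every Poincar\'e measure on \(\R^d\) is uniformly rectifiable. The constant in Definition \ref{def:UR} depends only on \(d\) and on the doubling and Poincar\'e constants.
\end{theorem}
\begin{proof}
For \(K\in\N\), define
\[
S_K\coloneqq\sup_{x_0\in X,\ k_0\in\Z}\ \fint_{B(x_0,r_{k_0})}\sum_{k=k_0}^{k_0+K}\alpha(x,r_k)^2\,\d\mu(x)\leq K+1.
\]
Fix \(B=B(x_0,r_{k_0})\). We square the inequality of Lemma \ref{lem:contraction}, integrate over \(B\) and sum over \(k\). Using \eqref{eq:delta_Carleson}, Jensen's inequality, Fubini's theorem and doubling, we obtain
\[
\int_B\sum_{k=k_0}^{k_0+K}\alpha(x,r_k)^2\,\d\mu(x)\leq CC_l^2\mu(B)+C4^{-l}\int_{3B}\sum_{k=k_0+l}^{k_0+l+K}\alpha(x,r_k)^2\,\d\mu(x).
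\]
Cover \(X\cap3B\) by balls of radius \(r_{k_0+l}\), centred in \(X\cap3B\), whose overlap is bounded in terms of \(d\). This shows that the last integral is at most \(CS_K\mu(B)\), with \(C\) independent of \(l\). Hence \(S_K\leq CC_l^2+C4^{-l}S_K\). Choosing \(l\) large, we get a bound on \(S_K\) that does not depend on \(K\).
\end{proof}

We shall also need to know that the approximating plane rarely changes. This information involves only the set \(X\), and the measure enters only through an average.
\begin{proposition}\label{prop:regimes}
Let \(\eps>0\), \(x_0\in X\) and \(R>0\). There is a Borel function \(N\) with \(\fint_{B(x_0,R)}N\,\d\mu\leq C_\eps\) and the following property. For \(\mu\)-a.e.\ \(x\in B(x_0,R)\), the interval \((0,R]\) can be partitioned into at most \(N(x)\) intervals, each of which satisfies one of these conditions:
\begin{itemize}
\item[\(\rm i)\)] The ratio between its endpoints is at most \(2\).
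\item[\(\rm ii)\)] There is a subspace \(V\) such that \(\beta(x,r,V)\leq\eps\) for every \(r\) in the interval.
\end{itemize}
The constant \(C_\eps\) depends only on \(\eps\), \(d\) and the doubling and Poincar\'e constants.
\end{proposition}
\begin{proof}
We may assume \(R=r_{k_0}\). Put \(\eps'\coloneqq3^{-d}\eps/6\). By \eqref{eq:one_scale_flat} and \eqref{eq:F1}, there is \(\delta_1\in(0,\delta_0]\) such that \(\delta_k(x)\leq\delta_1\) implies \(\beta(x,r,V_k(x))\leq\eps'\) for all \(r\in[r_{k+1},r_k]\). Call \(k\) \emph{bad} for \(x\) if \(\delta_k(x)>\delta_1\). By uniform continuity, there is \(\eta>0\) such that \(|A_P-A_{P'}|\leq2\eta\) implies \(\|\Phi(A_P)-\Phi(A_{P'})\|\leq\eps'\), for any cubes \(P,P'\).

Cut the sequence \(k_0,k_0+1,\dots\) before and after each bad index. For each grid, cut it also between the blocks given by Theorem \ref{thm:universal} iv) for the cube \(Q^t_{k_0}(x)\). By that theorem and \eqref{eq:delta_Carleson}, the number \(N(x)\) of pieces has mean at most \(C_\eps\). To each piece we associate the union of the intervals \((r_{k+1},r_k]\) over its indices.

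A piece consisting of a bad index satisfies i). In any other piece, sort the projections \(\pi_{V_k(x)}=\Phi(A_{Q_k(x)})\) into \(3^d\) classes, according to the grid of \(Q_k(x)\). Each class has diameter at most \(\eps'\). Consecutive projections differ by at most \(4\eps'\), by \eqref{eq:F3} at the scale \(r_{k+1}\). Therefore any two projections in the piece differ by at most \(5\cdot3^d\eps'\). By \eqref{eq:F2}, condition ii) holds with any of the corresponding subspaces.
\end{proof}

\section{Uniqueness of the Poincar\'e measure on a closed set}
In this last section we compare two measures with the same support. We begin with a range of scales on which the support stays close to translates of a single subspace. Set \(\kappa\coloneqq3\sqrt d\).

\begin{proposition}\label{prop:flat}
There is \(\eps_0=\eps_0(d)>0\) with the following property. Let \(\mu,\nu\) be uniformly rectifiable measures with the same support \(X\). Fix \(x_0\in X\), \(R>0\) and an \(n\)-dimensional subspace \(V\). Call a pair \((x,r)\in(X\cap B(x_0,R))\times(0,R]\) \emph{flat} if \(\beta(x,s,V)\leq\eps_0\) for all \(s\in[r,4\kappa R]\). For \(\Lambda>0\), let \(Z_\Lambda\) be the set of points \(x\) such that
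\[
\bigg|\log\frac{r^{-n}\,\nu(B(x,r))}{R^{-n}\,\nu(B(x_0,R))}\bigg|>\Lambda\quad\text{ for some flat pair }(x,r).
\]
Then, in the sense of outer measures,
\[
\frac{\mu(Z_\Lambda)}{\mu(B(x_0,R))}+\frac{\Haus^n(\pi_V(Z_\Lambda))}{R^n}\leq Ce^{-\theta\Lambda}.
\]
\end{proposition}
\begin{proof}
Assume \(R=1\). If \(n=0\) and \((x,r)\) is flat, then \(X\cap B(x,4\kappa)=X\cap B(x,r)\), so \(Z_\Lambda\) is empty for large \(\Lambda\). Hence we suppose \(n\geq1\), identify \(V\) with \(\R^n\), and write \(\pi=\pi_V\). Let \(U\coloneqq B(x_0,3\kappa)\) and \(\bar\mu\coloneqq\pi_*(\mu|_U)\). Steps 1--3 are written for \(\mu\), and apply equally to \(\nu\).

\textsc{Step 1: hat functions.} Let \(\Theta(z)\coloneqq\prod_{i=1}^n(1-|z_i|)^+\). For \(k\geq0\) and \(j\in\Z^n\), the function \(\Theta_{k,j}(z)\coloneqq\Theta(2^kz-j)\) has integral \(2^{-kn}\) and support \(I_{k,j}\coloneqq2^{-k}(j+[-1,1]^n)\). With \(c_m\coloneqq\Theta(m/2)\), we have
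\begin{equation}\label{eq:refinement}
\sum_j\Theta_{k,j}=1,\qquad\Theta_{k,j}=\sum_{m\in\{-1,0,1\}^n}c_m\,\Theta_{k+1,2j+m}.
\end{equation}
We call \((k,j)\) a \emph{state}, and the states \((k+1,2j+m)\) in this sum its \emph{successors}. Their cubes are contained in \(I_{k,j}\). We set \(w^\mu_{k,j}\coloneqq2^{kn}\int\Theta_{k,j}\,\d\bar\mu\). A state \((k,j)\) is \emph{active}, with \emph{witness} \(x\), if \((x,2^{-k})\) is flat and \(\pi x\in I_{k,j}\). If a successor of \((k,j)\) is active, then so is \((k,j)\), with the same witness.

\textsc{Step 2: estimates at an active state.} Let \((k,j)\) be active with witness \(x\), let \((k+1,j')\) be a successor, and put \(Y_{k,j}\coloneqq X\cap U\cap\pi^{-1}(I_{k,j})\). If \(y\in Y_{k,j}\) and \(|y-x|\geq2^{-k}\), flatness at scales slightly larger than \(|y-x|\) gives \(|\pi_V^\perp(y-x)|\leq\eps_0|y-x|\). Since \(I_{k,j}\) has diameter at most \(2\sqrt d\,2^{-k}\), for small \(\eps_0\) we deduce that
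\begin{equation}\label{eq:cone}
|y-x|\leq\kappa2^{-k},\qquad|\pi_V^\perp(y-x)|\leq2\kappa\eps_02^{-k}\quad\text{ for all }y\in Y_{k,j}.
\end{equation}
Conversely, every point of \(x+V\) that projects into \(I_{k,j}\) lies within distance \(\kappa\eps_02^{-k}\leq2^{-k}/100\) of \(X\). Hence each of \(\Theta_{k,j}\circ\pi\) and \(\Theta_{k+1,j'}\circ\pi\) is bounded below by a dimensional constant on some ball of radius \(2^{-k}/8\), centred in \(X\) and contained in \(B(x,\kappa2^{-k})\). By doubling,
\begin{equation}\label{eq:comparable}
w^\mu_{k+1,j'}\approx w^\mu_{k,j}\approx2^{kn}\mu\big(B(x,2^{-k})\big).
\end{equation}
We claim that, with \(r\coloneqq4\kappa2^{-k}\),
\begin{equation}\label{eq:increment}
|w^\mu_{k+1,j'}-w^\mu_{k,j}|\leq C\alpha_\mu(y,r)\,w^\mu_{k,j}\quad\text{ for every }y\in Y_{k,j}.
\end{equation}
By \eqref{eq:comparable}, we may assume that \(\alpha_\mu(y,r)\) is so small that Lemma \ref{lem:alpha} applies with \(\omega(\alpha_\mu(y,r))\leq\eps_0\). Let \(\sigma\) be the optimal flat measure, \(L\) its plane, and \(V'\) the subspace parallel to \(L\). We have \(\beta(y,r/2,V)\leq4\eps_0\) by \eqref{eq:F1}, so \(\|\pi_V-\pi_{V'}\|\leq10\eps_0\) by \eqref{eq:F3}. Also \(\dist(y,L)\leq\eps_0r\). Thus, if \(\eps_0\) is small in terms of \(d\), the plane \(L\) is a graph over \(V\), and \(|\pi_V^\perp(y'-x)|\leq2^{-k}\) for all \(y'\in L\cap\pi^{-1}(I_{k,j})\). By \eqref{eq:cone}, the same bound holds on \(Y_{k,j}\). Consider
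\[
f\coloneqq2^n\Theta_{k+1,j'}-\Theta_{k,j},\qquad F(y')\coloneqq f(\pi y')\,\min\Big\{1,\big(2-2^k|\pi_V^\perp(y'-x)|\big)^+\Big\}.
\]
The function \(F\) is \(C2^k\)-Lipschitz and vanishes outside \(B(x,2\kappa2^{-k})\subseteq U\cap B(y,r)\). Moreover \(\int F\,\d\mu=\int f\,\d\bar\mu=2^{-kn}(w^\mu_{k+1,j'}-w^\mu_{k,j})\). Finally \(\int F\,\d\sigma\) is a multiple of \(\int_Vf\,\d\Haus^n=0\). The definition of \(\alpha_\mu\) now gives \eqref{eq:increment}.

\textsc{Step 3: martingales.} Fix an active state \((0,j_0)\). Let \(\PP\) be the law of the random path \(j_{k+1}=2j_k+m_k\), where the \(m_k\in\{-1,0,1\}^n\) are independent and take the value \(m\) with probability \(2^{-n}c_m\). Let \(\F_k\) be generated by \(j_0,\dots,j_k\). Since \(\sum_jc_{j'-2j}=1\) for every \(j'\), induction gives
\[
\PP(j_i=j'\,|\,\F_k)\leq2^{(k-i)n}\quad\text{ for }i\geq k.
\]
By \eqref{eq:refinement}, \(w^\mu_{k,j_k}\) is a \(\PP\)-martingale. Stop it at the first time \(T\) at which \((k,j_k)\) is not active, divide it by \(w^\mu_{0,j_0}\), and call the result \(M^\mu_k\). Let \(\QQ_\mu\) be the probability measure with density \(M_k^\mu\) on each \(\F_k\). By \eqref{eq:comparable}, \(M^\mu_{k+1}\approx M^\mu_k\).

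We verify condition ii) of Lemma \ref{lem:martingale}. It is trivial on atoms of \(\F_k\) where \(T\leq k\). Consider an atom on which \((k,j_k)=(k,j)\) is active, with witness \(x\). For \(i\geq k\), the conditional \(\QQ_\mu\)-probability of reaching an active state \((i,j')\) is zero unless \(I_{i,j'}\subseteq I_{k,j}\), and it is at most
\[
2^{(k-i)n}\,\frac{w^\mu_{i,j'}}{w^\mu_{k,j}}=\frac{\int\Theta_{i,j'}\,\d\bar\mu}{\int\Theta_{k,j}\,\d\bar\mu}.
\]
We average the square of \eqref{eq:increment} at the state \((i,j')\) over \(y\), against the measure \((\Theta_{i,j'}\circ\pi)\,\mu|_U\), and we sum over \(j'\) and \(i\). Using \eqref{eq:refinement} and \eqref{eq:comparable}, we get
\[
\EE_{\QQ_\mu}\bigg[\sum_{i\geq k}\Big(\frac{M^\mu_{i+1}}{M^\mu_i}-1\Big)^2\,\bigg|\,\F_k\bigg]\leq\frac{C}{\mu(B(x,2^{-k}))}\int_{Y_{k,j}}\sum_{i\geq k}\alpha_\mu(y,4\kappa2^{-i})^2\,\d\mu(y).
\]
The right-hand side is bounded, by \eqref{eq:cone} and uniform rectifiability. Thus Lemma \ref{lem:martingale} applies to the pair \((\PP,\QQ_\mu)\), and likewise to \((\PP,\QQ_\nu)\).

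\textsc{Step 4: conclusion.} Let \(\Gamma\) be the family of finite paths \(\gamma=(j_0,\dots,j_k)\) of active states along which \(|\log M^\nu|\) exceeds \(\Lambda\) for the first time at step \(k\). They define disjoint events, whose union we call \(E\). The maximal inequality gives \(\PP(\sup_kM^\nu_k>e^\Lambda)\leq e^{-\Lambda}\) and \(\QQ_\nu(\sup_k1/M_k^\nu>e^\Lambda)\leq e^{-\Lambda}\). By Step 3, it follows that
\[
\PP(E)+\QQ_\mu(E)\leq Ce^{-\theta\Lambda}.
\]
Define \(H_{j_0}\coloneqq\sum_{\gamma\in\Gamma}2^{kn}\PP(\gamma)\,\Theta_{k,j_k}\), where \((k,j_k)\) is the last state of \(\gamma\). Then
\begin{equation}\label{eq:H}
\int H_{j_0}\,\d\bar\mu=w^\mu_{0,j_0}\,\QQ_\mu(E),\qquad\int_VH_{j_0}\,\d\Haus^n=\PP(E).
\end{equation}
Let \(x\in Z_{\Lambda+C_0}\), where \(C_0\) is a large constant. By doubling and \eqref{eq:comparable}, there is \(k\) such that every state \((k,j)\) with \(\Theta_{k,j}(\pi x)>0\) is active and satisfies \(|\log(w^\nu_{k,j}/w^\nu_{0,j_0})|>\Lambda\). Iterating \eqref{eq:refinement}, we can write \(\Theta_{0,j_0}(\pi x)\) as the sum of \(2^{kn}\PP(\gamma)\Theta_{k,j_k}(\pi x)\) over all paths \(\gamma\) with \(k\) steps. Every path giving a non-zero term extends an element of \(\Gamma\). Regrouping the terms by means of \eqref{eq:refinement}, we find \(H_{j_0}(\pi x)\geq\Theta_{0,j_0}(\pi x)\).

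All states \((0,j_0)\) with \(\Theta_{0,j_0}(\pi x)>0\) are active, so \(\sum_{j_0}H_{j_0}\geq1\) on \(\pi(Z_{\Lambda+C_0})\), the sum being over the active initial states. There are at most \(C\) of these, and \(w^\mu_{0,j_0}\approx\mu(B(x_0,1))\) for each. The statement now follows from \eqref{eq:H}.
\end{proof}

Propositions \ref{prop:regimes} and \ref{prop:flat} together give the main result:
\begin{theorem}[Classification of the Poincar\'e measures on a closed set]\label{thm:main}
Let \(X\subseteq\R^d\) be the support of a Poincar\'e measure \(\mu\), and let \(\nu\) be a doubling measure with support \(X\). Then the following conditions are equivalent:
\begin{itemize}
\item[\(\rm i)\)] \(\nu\) is a Poincar\'e measure.
\item[\(\rm ii)\)] \(\nu\) is uniformly rectifiable.
\item[\(\rm iii)\)] \(\nu\) is \(A_\infty\)-equivalent to \(\mu\).
\end{itemize}
In each implication, the constants depend only on \(d\) and on the constants in the hypotheses.
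\end{theorem}
\begin{proof}
The implication \({\rm i)}\Longrightarrow{\rm ii)}\) is Theorem \ref{thm:UR}, and \({\rm iii)}\Longrightarrow{\rm i)}\) is Proposition \ref{prop:easy}. Assume ii). For an intrinsic cube \(Q\) of Theorem \ref{thm:cubes}, put \(M_Q\coloneqq\mu(Q)/\nu(Q)\). By doubling, the values of \(M\) on a cube and on its parent are comparable. We shall find a constant \(\Lambda_*\) such that, for every intrinsic cube \(S_0\),
\begin{equation}\label{eq:goal}
\mu\Big(\bigcup\big\{Q\subseteq S_0\;\big|\;M_Q>\Lambda_*M_{S_0}\big\}\Big)\leq\frac12\,\mu(S_0).
\end{equation}
This is condition i) of Lemma \ref{lem:martingale} for the normalised restrictions of \(\nu\) and \(\mu\) to any intrinsic cube. Hence it gives the inequalities defining \(A_\infty\)-equivalence on cubes. They extend to balls, because a ball centred in \(X\) is covered by boundedly many cubes of comparable size, whose measures are comparable to that of the ball.

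\textsc{Step 1: stopping cubes.} For a cube \(S\), let \(V_S\) be a subspace minimising \(\beta(x_S,\ell(S),\cdot)\). We say that a strict descendant \(Q\) of \(S\) is \emph{\(S\)-flat} if
\[
\beta(y,s,V_S)\leq\eps_0\quad\text{ for all }y\in Q\text{ and }s\in[\ell(Q),4\kappa\ell(S)].
\]
The \emph{stopping cubes} of \(S\) are its maximal strict descendants that are not \(S\)-flat. Let \(\mathcal S_0\coloneqq\{S_0\}\), and let \(\mathcal S_{i+1}\) consist of the stopping cubes of the elements of \(\mathcal S_i\).

Put \(\eps\coloneqq\eps_0/22\). Let \(S'\) be a stopping cube of \(S\), and let \(x\in S'\). We claim that no subspace \(V\) satisfies \(\beta(x,s,V)\leq\eps\) for all \(s\) in the interval \(I(S',S)\coloneqq[\ell(S'),12\kappa\ell(S)]\). Indeed, for such a \(V\), \eqref{eq:F1} gives \(\beta(x_S,\ell(S),V)\leq4\eps\), and hence \(\|\pi_V-\pi_{V_S}\|\leq16\eps\) by \eqref{eq:F3} and the choice of \(V_S\). For \(y\in S'\) and \(s\in[\ell(S'),4\kappa\ell(S)]\) we have \(B(y,s)\subseteq B(x,3s)\), so \eqref{eq:F1} and \eqref{eq:F2} give \(\beta(y,s,V_S)\leq6\eps+16\eps=\eps_0\). Then \(S'\) would be \(S\)-flat, which is false.

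Apply Proposition \ref{prop:regimes} with this \(\eps\) to the ball \(B(x_{S_0},12\kappa\ell(S_0))\). Suppose that \(x\in S_i\in\mathcal S_i\) for \(i=0,\dots,K\). By the claim, each interval \(I(S_{i+1},S_i)\) contains an endpoint of the partition associated with \(x\). These intervals have bounded overlap, because \(\ell(S_{i+1})\leq\varrho\,\ell(S_i)\). Therefore \(K\leq CN(x)\). By Chebyshev's inequality, we can fix a constant \(K\) such that
\[
\mu\Big(\bigcup\mathcal S_K\Big)\leq\frac14\,\mu(S_0).
\]

\textsc{Step 2: densities.} Let \(S\in\mathcal S_i\) with \(i<K\). We apply Proposition \ref{prop:flat} with \(x_0=x_S\), \(R=\ell(S)\) and \(V=V_S\), first to the pair \((\mu,\nu)\) and then to the pair \((\mu,\mu)\). This is allowed, since \(\mu\) is uniformly rectifiable by Theorem \ref{thm:UR}. The powers of the radii cancel in the quotient of the two densities. We thus obtain a constant \(\Lambda_1\) and a set \(Z_S\) with \(\mu(Z_S)\leq\mu(S)/(4K)\), such that \(M_Q\leq\Lambda_1M_S\) for every \(S\)-flat cube \(Q\) containing a point \(x\in S\setminus Z_S\). After enlarging \(\Lambda_1\geq1\), the same bound holds for the stopping cube of \(S\) containing \(x\), if there is one, because its parent is either \(S\) or \(S\)-flat.

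The cubes of each \(\mathcal S_i\) are disjoint, so the union of \(\bigcup\mathcal S_K\) and of all the sets \(Z_S\) has measure at most \(\mu(S_0)/2\). For \(x\in S_0\) outside this union, every cube \(Q\subseteq S_0\) containing \(x\) satisfies \(M_Q\leq\Lambda_1^KM_{S_0}\). This proves \eqref{eq:goal}.
\end{proof}

The common null sets of the Poincar\'e measures on \(X\) can be described without mentioning any of them. For \(n=0,\dots,d\), let \(X_n\) be the set of points \(x\in X\) such that \(\lim_{r\to0}\beta(x,r,V)=0\) for some \(n\)-dimensional subspace \(V\). These sets are disjoint by \eqref{eq:F3}.
\begin{theorem}[Null sets of a Poincar\'e measure]\label{thm:null}
Let \(\mu\) be a Poincar\'e measure with support \(X\). Then a Borel set \(E\subseteq X\) satisfies \(\mu(E)=0\) if and only if \(\Haus^n(E\cap X_n)=0\) for every \(n=0,\dots,d\).
\end{theorem}
\begin{proof}
By Proposition \ref{prop:regimes}, for \(\mu\)-a.e.\ \(x\) and every \(i\geq1\) there is a subspace \(V_i\) such that \(\beta(x,r,V_i)\leq1/i\) for all small \(r\). By \eqref{eq:F3} the projections \(\pi_{V_i}\) converge to some \(\pi_V\), and \(\beta(x,r,V)\to0\) by \eqref{eq:F2}. Thus \(\mu\) is concentrated on \(\bigcup_nX_n\).

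Again by \eqref{eq:F2}, \(X_n\) is covered by countably many sets of the form
\[
G=\big\{x\in X\cap B(x_0,R)\;\big|\;\beta(x,s,V)\leq\eps_0\text{ for all }s\leq4\kappa R\big\},\quad\text{ with }\dim V=n.
\]
For \(x,y\in G\) we have \(|\pi_V^\perp(x-y)|\leq\eps_0|x-y|\), so \(\pi_V\) is bi-Lipschitz on \(G\). Proposition \ref{prop:flat} with \(\nu=\mu\) then shows that \(G\cap\bigcap_\Lambda Z_\Lambda\) is negligible for both \(\mu\) and \(\Haus^n\). At every other point \(x\in G\), the ratio \(\mu(B(x,r))/r^n\) stays bounded away from \(0\) and \(\infty\) as \(r\to0\). By the standard density estimates \cite[Theorem 6.9]{Mat}, \(\mu\) and \(\Haus^n\) have the same null sets in \(G\).
\end{proof}

On an Ahlfors regular set, no change of measure can create a Poincar\'e inequality:
\begin{corollary}
Let \(X\subseteq\R^d\) be closed, with \(\Haus^q(X\cap B(x,r))\approx r^q\) for some real \(q>0\), all \(x\in X\) and all \(r<{\rm diam}\,X\). If \(X\) is the support of some Poincar\'e measure, then \(\Haus^q|_X\) is a Poincar\'e measure.
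\end{corollary}
\begin{proof}
Let \(\nu\coloneqq\Haus^q|_X\). We repeat the proof of \({\rm ii)}\Longrightarrow{\rm iii)}\) in Theorem \ref{thm:main}, with a smaller number \(\eps_1\) in place of \(\eps_0\). There, the uniform rectifiability of \(\nu\) served only to bound the oscillation of \(\log(r^{-n}\nu(B(x,r)))\) over flat pairs, where \(n=\dim V_S\). If \(n=0\), this quantity is constant. If \(n\geq1\) and \(\beta(x,r,V_S)\leq\eps_1\), then \(r\leq2\,{\rm diam}\,X\), and the cardinality of a maximal \(4\eps_1r\)-separated subset of \(X\cap B(x,r)\) is comparable both to \(\eps_1^{-n}\) and to \(\eps_1^{-q}\). For small \(\eps_1\) this forces \(n=q\), so \(r^{-n}\nu(B(x,r))\approx1\). Hence \(\nu\) is \(A_\infty\)-equivalent to the given Poincar\'e measure, and Proposition \ref{prop:easy} applies.
\end{proof}

\begin{remark}{\rm
The equivalence of i) and iii) in Theorem \ref{thm:main} is invariant under bi-Lipschitz maps. It therefore holds on every complete metric space that embeds bi-Lipschitzly into some \(\R^d\). By \cite{Sch}, it fails on general metric spaces. In the special case \(X=\R^d\), \(\mu=\mathcal L^d\), condition iii) is the classical Muckenhoupt condition. For Ahlfors regular \(\mu\), Theorem \ref{thm:UR} contains the result of \cite{Azz}.
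\fr}\end{remark}
\begin{remark}{\rm
The existence of one Poincar\'e measure on \(X\) cannot be dropped from Theorem \ref{thm:main}: the length measure on two parallel lines is uniformly rectifiable, but its support is disconnected. We do not characterise the closed sets that carry a Poincar\'e measure. Note also that the exponent \(p\) may change within an \(A_\infty\) class, as it already does on the real line \cite{BBK}.
\fr}\end{remark}

\begin{thebibliography}{99}
\bibitem{ABM} G.~Alberti, D.~Bate and A.~Marchese, \emph{On the closability of differential operators}, J. Funct. Anal. 289 (2025), 111029.
\bibitem{AM} G.~Alberti and A.~Marchese, \emph{On the differentiability of Lipschitz functions with respect to measures in the Euclidean space}, Geom. Funct. Anal. 26 (2016), 1--66.
\bibitem{AS} S.~N.~Armstrong and C.~K.~Smart, \emph{Quantitative stochastic homogenization of convex integral functionals}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 423--481.
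\bibitem{Azz} J.~Azzam, \emph{Poincar\'e inequalities and uniform rectifiability}, Rev. Mat. Iberoam. 37 (2021), 2161--2190.
\bibitem{ADT} J.~Azzam, G.~David and T.~Toro, \emph{Wasserstein distance and the rectifiability of doubling measures: part I}, Math. Ann. 364 (2016), 151--224.
\bibitem{ATT} J.~Azzam, X.~Tolsa and T.~Toro, \emph{Characterization of rectifiable measures in terms of \(\alpha\)-numbers}, Trans. Amer. Math. Soc. 373 (2020), 7991--8037.
\bibitem{BBK} J.~Bj\"orn, S.~Buckley and S.~Keith, \emph{Admissible measures in one dimension}, Proc. Amer. Math. Soc. 134 (2006), 703--705.
\bibitem{Buc} S.~M.~Buckley, \emph{Summation conditions on weights}, Michigan Math. J. 40 (1993), 153--170.
\bibitem{CES} I.~Caama\~no, S.~Eriksson-Bique and E.~Soultanis, \emph{Embeddability and rectifiability of Lipschitz differentiability spaces}, arXiv:2609.06700.
\bibitem{Che} J.~Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999), 428--517.
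\bibitem{Chr} M.~Christ, \emph{A \(T(b)\) theorem with remarks on analytic capacity and the Cauchy integral}, Colloq. Math. 60/61 (1990), 601--628.
\bibitem{CF} R.~R.~Coifman and C.~Fefferman, \emph{Weighted norm inequalities for maximal functions and singular integrals}, Studia Math. 51 (1974), 241--250.
\bibitem{DMM} G.~Dal Maso and L.~Modica, \emph{Nonlinear stochastic homogenization and ergodic theory}, J. Reine Angew. Math. 368 (1986), 28--42.
\bibitem{DS} G.~David and S.~Semmes, \emph{Analysis of and on uniformly rectifiable sets}, Amer. Math. Soc., 1993.
\bibitem{DMR} G.~De Philippis, A.~Marchese and F.~Rindler, \emph{On a conjecture of Cheeger}, in: Measure theory in non-smooth spaces, De Gruyter, 2017, 145--155.
\bibitem{DPR} G.~De Philippis and F.~Rindler, \emph{On the structure of \(\mathcal A\)-free measures and applications}, Ann. of Math. 184 (2016), 1017--1039.
\bibitem{DLP} S.~Di Marino, D.~Lu\v{c}i\'{c} and E.~Pasqualetto, \emph{A short proof of the infinitesimal Hilbertianity of the weighted Euclidean space}, C. R. Math. 358 (2020), 817--825.
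\bibitem{EB} S.~Eriksson-Bique, \emph{Characterizing spaces satisfying Poincar\'e inequalities and applications to differentiability}, Geom. Funct. Anal. 29 (2019), 119--189.
\bibitem{FKP} R.~A.~Fefferman, C.~E.~Kenig and J.~Pipher, \emph{The theory of weights and the Dirichlet problem for elliptic equations}, Ann. of Math. 134 (1991), 65--124.
\bibitem{Gal} G.~P.~Galdi, \emph{An introduction to the mathematical theory of the Navier--Stokes equations}, 2nd ed., Springer, 2011.
\bibitem{HaK} P.~Haj{\l}asz and P.~Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. 145 (2000), no.~688.
\bibitem{HeK} J.~Heinonen and P.~Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry}, Acta Math. 181 (1998), 1--61.
\bibitem{HyK} T.~Hyt\"onen and A.~Kairema, \emph{Systems of dyadic cubes in a doubling metric space}, Colloq. Math. 126 (2012), 1--33.
\bibitem{Kei} S.~Keith, \emph{Modulus and the Poincar\'e inequality on metric measure spaces}, Math. Z. 245 (2003), 255--292.
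\bibitem{MTW} J.~M.~Mackay, J.~T.~Tyson and K.~Wildrick, \emph{Modulus and Poincar\'e inequalities on non-self-similar Sierpi\'nski carpets}, Geom. Funct. Anal. 23 (2013), 985--1034.
\bibitem{Mat} P.~Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge Univ. Press, 1995.
\bibitem{Mer} A.~Merlo, \emph{On the WALA conjecture, Alberti representations and applications}, arXiv:2605.29804.
\bibitem{Sch} A.~Schioppa, \emph{Poincar\'e inequalities for mutually singular measures}, Anal. Geom. Metr. Spaces 3 (2015), 40--45.
\bibitem{Tol} X.~Tolsa, \emph{Uniform rectifiability, Calder\'on--Zygmund operators with odd kernel, and quasiorthogonality}, Proc. Lond. Math. Soc. 98 (2009), 393--426.
\end{thebibliography}

\end{document}
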